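\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\ee}{\mathbf e}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\mult}{\operatorname{mult}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\trop}{\mathrm{trop}}

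\begin{document}

\title[Higher genus curves on toric varieties]{Tropical curves and the asymptotic count of higher genus curves on toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count smooth curves of any fixed genus on a toric variety of any dimension, with an error term that saves one power of the contact orders with the toric boundary. To this accuracy their number equals both the logarithmic Gromov--Witten invariant and an explicit count of non-superabundant tropical curves. The proof uses periods of real normalized differentials and o-minimality.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

Tropical curves count algebraic curves on toric surfaces in every genus, by Mikhalkin \cite{Mi}, and rational curves on toric varieties of every dimension, by Nishinou and Siebert \cite{NS}. The latter paper identifies the obstacle to a common generalization. In positive genus and dimension $n\ge3$ one meets \emph{superabundant} tropical curves, which move in families of more than the expected dimension.

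Tropical curves that are not superabundant can be lifted and counted \cite{Ni,Ty,CFPU,MR}, but it was not known how many algebraic curves this misses. In genus one the lifting problem was settled in \cite{Sp,RSW}. Cela and Koyama \cite{CK} recently obtained an exact enumerative formula in that case, and Koyama \cite{Ko} compared it with the virtual count for threefolds. In higher genus there are general results on virtual counts \cite{ACGS,Pa,RU}. For the actual number of curves with $g\ge2$ and $n\ge3$ we know of no general formula, exact or approximate.

This paper determines the leading term of that number for all $g$ and $n$. Fix the incidence conditions and the number of points of contact with the toric boundary, and let the tuple $\Delta$ of contact orders vary. The counts have order at most $|\Delta|^D$ for an explicit $D$. Our main result, Theorem~\ref{main}, says that
\[
N^\alg_\Delta=N^\trop_\Delta+O(|\Delta|^{D-1})=N^\vir_\Delta+O(|\Delta|^{D-1}).
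\]
Here $N^\alg_\Delta$ counts smooth curves, $N^\vir_\Delta$ is the logarithmic Gromov--Witten invariant, and $N^\trop_\Delta$ involves no superabundant curves. The common leading term is an integral over tropical curves with real slopes. For $n\ge 3$ we show that it is nonzero for general data whenever the curves are expected to move modulo the torus. For threefolds only trivalent graphs with rational vertices contribute. From dimension four on this is false even asymptotically: vertices of genus $\gamma\ge2$ and valence $(n-3)\gamma+3$ appear, and we compute their weights.

The idea is to drop the condition that the periods of $d\log f$ be integral. The curves then become lattice points in a region of bounded complexity, and their number is approximately a volume. To compute a volume one may discard null sets, and by Sard's theorem superabundance occurs only on a null set of real slopes.

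Several ingredients come from elsewhere. Counting torsion values by the volume of a Betti map is done for elliptic surfaces in \cite{CDMZ}. Tropical curves with real slopes were introduced by Lang \cite{La} as limits of harmonic amoebas; see also \cite{GKN,Ic}. Section~4 follows the ideas of \cite{ABBF,BBHJ,Al} on heights, singular metrics and Segre classes.

The result has limits. We do not give an exact formula for an individual $\Delta$. Our constants depend on the number of contact points, so curves of growing degree transverse to the boundary are not covered. The Main Theorem needs notions from the first six sections and is stated and proved in Section~7.
\smallskip

\noindent\emph{Conventions.}\ \ We work over $\CC$. Points of orbifolds are counted with weight $1/|\Aut|$. Let $N=\ZZ^n$, $n\ge2$, with the Euclidean norm, let $T=N\otimes\CC^*$, and put $\ee(z)=\exp(2\pi iz)$. We fix $g\ge0$, $e\ge3$ and proper subspaces $L_1,\dots,L_l\subset N_\QQ$ of codimensions $c_j$, with
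\[
\textstyle\bigcap_j L_j=0,\qquad \sum_j(c_j-1)=e+(n-3)(1-g).
\]
They define subtori $T_j\subset T$. The cokernel of $N\to\bigoplus_jN/(L_j\cap N)$ has a torsion subgroup of order $\delta$ and a free quotient $Q$ of rank $r$. The class in $Q_\CC$ of $(z_j)\in N_\CC^l$ is written $[z_j]$. Put
\[
d=3g-3+e+l=ng+r,\qquad D=2ng+r.
\]
Thus $\M=\M_{g,e+l}$ has dimension $d$. A \emph{degree} is a tuple $\Delta=(v_1,\dots,v_e)$ of nonzero vectors of $N$ with sum zero. A \emph{real degree} is any such tuple in $N_\RR$, zero entries allowed. Implied constants depend only on $n,g,e$ and $\mathbf L=(L_j)$, unless stated otherwise.

\section{Tropical curves with real slopes}

Let $\Gamma$ be a stable graph of genus $g$ with $e+l$ labelled legs. We call the first $e$ legs \emph{ends} and the others \emph{markings}. Write $\Gamma^{[1]}$ for the set of bounded edges, oriented arbitrarily, $g_V$ for the genus of a vertex $V$, and $h=b_1(\Gamma)$.

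A \emph{flow} of real degree $\Delta$ assigns slopes $w_E\in N_\RR$ to the edges so that the outgoing slopes at every vertex sum to zero. Here the $i$-th end has slope $v_i$ and the markings have slope $0$. The slopes of the $h$ edges outside a spanning tree are coordinates on the space of flows, and they define a Lebesgue measure $dw$.

Any flow can be \emph{pruned} by subtracting directed cycles from each of its $n$ coordinates until none is left. This increases no $|w_E|$. Each coordinate of the result is a sum of paths between ends, so the result has size $O(|\Delta|)$.

Choose paths $\gamma_j$ from the first marking to the $j$-th. For a $1$-chain $c$ put $\ell w(c)=\sum_Ec_E\ell_Ew_E$, and define a linear map
\[
M_w:\RR^{\Gamma^{[1]}}\to\operatorname{Hom}(H_1(\Gamma),N_\RR)\oplus Q_\RR,\qquad
\ell\mapsto\big(c\mapsto\ell w(c),\ [\ell w(\gamma_j)]\big).
\]
Denote its first component by $C_w$. Changing the paths composes $M_w$ with an integral shear that fixes $Q_\RR$.

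\begin{definition}
A \emph{tropical curve} is a triple $(\Gamma,w,\ell)$ with all $\ell_E>0$ and $C_w\ell=0$. It is \emph{superabundant} if $C_w$ is not surjective, and \emph{regular} if $M_w$ is bijective. It \emph{matches} $A\in Q_\RR$ if $M_w\ell=(0,A)$. The set of flows of regular curves on $\Gamma$ matching $A$ is denoted $R_\Gamma(A)$.
\end{definition}

A tropical curve maps the metric graph $(\Gamma,\ell)$ to $N_\RR$, uniquely up to translation. It matches $[A_j]$ when some translate sends the $j$-th marking into $A_j+L_j\otimes\RR$ for all $j$.

\begin{lemma}\label{sard}
Fix $\Gamma$ and $\Delta$.

1) For $\ell>0$ there is a unique flow $w(\ell)$ with $C_{w(\ell)}\ell=0$, and $w(\ell)=O(|\Delta|)$.

2) The flows of superabundant tropical curves form a null set.
\end{lemma}

\begin{proof}
The equation $C_w\ell=0$ says that $w$ minimizes the strictly convex function $\sum\ell_E|w_E|^2$. The minimizer is pruned, which gives (1). Differentiation gives $C_w\dot\ell=-C_{\dot w}\ell$ with $\dot w\in H_1(\Gamma,N_\RR)$. The map $\dot w\mapsto C_{\dot w}\ell$ comes from a positive definite form, so it is bijective. Hence the flows in (2) are the critical values of $\ell\mapsto w(\ell)$, and Sard's theorem applies.
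\end{proof}

\section{Periods of degenerating curves}

Let $(C,p_1,\dots,p_e,x_1,\dots,x_l)\in\M$ and let $\Delta$ be a real degree. There is a unique $N_\CC$-valued differential $\eta$ on $C$ with at most simple poles at the $p_i$, with integral $v_i$ around $p_i$, and with all periods in $N_\RR$. It is called \emph{real normalized}. For integral $\Delta$, a morphism $f:C\setminus\{p_i\}\to T$ of order $v_i$ at $p_i$ exists if and only if all periods lie in $N$. In that case $f$ is a translate of $\ee(\int\eta)$.

Let $P\in Q\otimes\CC^*$ be the image of $(P_j)\in T^l$. Call a point of $\M$ a \emph{solution} if the periods of $\eta$ lie in $N$ and $\ee([\int_{x_1}^{x_j}\eta])=P$. The map $T\to\prod T/T_j$ has kernel of order $\delta$ and cokernel $Q\otimes\CC^*$. So a solution carries exactly $\delta$ morphisms $f$ with $f(x_j)\in P_jT_j$ for all $j$, and other points carry none.

We now write down local equations. A \emph{chart} centered at a stable curve with dual graph $\Gamma$ is a small polydisc $U=S\times\mathbb D^{\Gamma^{[1]}}$ in its deformation space. The coordinates $(s,q)$ are chosen so that the node $E$ is smoothed as $xy=q_E$, with $x$ the coordinate at the tail of $E$. Put $q_E=\ee(\tau_E)$ and let $\tilde U$ be the space of pairs $(s,\tau)$. A \emph{strip} is a subset of $\tilde U$ defined by bounds on $\Re\tau$.

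Over $\tilde U$ choose the following cycles and paths, avoiding the $p_i$:
\begin{itemize}
\item symplectic bases $A_k,B_k$ of the normalized components, $1\le k\le g':=g-h$;
\item for each edge $E$ outside a spanning tree, the vanishing cycle $A_E$ and a lift $B_E$ of the corresponding cycle of $\Gamma$;
\item paths from $x_1$ to $x_j$ lifting the $\gamma_j$.
\end{itemize}
For $a\in N_\RR^{g'}$ and a flow $w$, let $\eta^{a,w}$ be the differential with the same polar parts as $\eta$ and with periods $a_k$ on $A_k$ and $w_E$ on $A_E$. Holomorphic differentials are determined by their $A$-periods also on the nodal fibers. Hence $\eta^{a,w}$ extends holomorphically over $U$ as a section of the relative dualizing sheaf twisted by $\sum p_i$. In the neck of any edge $E$ it has the form $(w_E+xf_1+yf_2)\,dx/2\pi ix$ with holomorphic $f_1(x,s,q)$ and $f_2(y,s,q)$. Its integral across the neck is therefore $w_E\tau_E$ plus a holomorphic function of $(s,q)$. Thus
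\begin{equation}\label{periods}
\Big(\int_{B_k}\eta^{a,w}\Big)_k=F(s,q),\qquad
\Big(\Big(\int_{B_E}\eta^{a,w}\Big)_E,\Big[\int_{x_1}^{x_j}\eta^{a,w}\Big]\Big)=M_w\tau+H(s,q),
\end{equation}
where $F$ and $H$ are holomorphic near $\overline U$ and linear in $(\Delta,a,w)$.

Let $b=(a,w,b',b'')\in\RR^D$, with $b'\in N_\RR^{g'}$ and $b''\in N_\RR^h\oplus Q_\RR$, and let $\rho\in Q_\RR$. Define a holomorphic map
\[
\Psi_{b,\rho}:\tilde U\to\CC^{ng+r},\qquad
\Psi_{b,\rho}=\big(F-b',\ M_w\tau+H-b''-i(0,\rho)\big).
\]
If $P=\ee(\alpha+i\rho)$, the solutions in $\tilde U$ are the zeros of the maps $\Psi_{b,\rho}$ with $b$ in the coset $\Lambda_\alpha=\ZZ^D+(0,\dots,0,\alpha)$.

Each $y\in\tilde U$ is a zero of $\Psi_{b,\rho}$ for exactly one pair $(b,\rho)=:\Phi(y)$, read off from the real normalized differential. Hence
\begin{equation}\label{R}
\Psi_{b,\rho}(y)=R(y)\big((b,\rho)-\Phi(y)\big)
\end{equation}
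with an $\RR$-linear isomorphism $R(y)$ independent of $\Delta$. In particular $d\Psi_{b,\rho}$ and $d\Phi$ have the same real rank at a zero. Other choices of cycles and paths leave $\rho$ unchanged, and they change $b$ by a volume preserving affine map.

\begin{lemma}\label{bounded}
If $\mathbb D$ is small, then on any strip $R(y)^{-1}$ is bounded and the $b$-component of $\Phi$ is $O(|\Delta|)$.
\end{lemma}

\begin{proof}
Put $\ell=\Im\tau$. For the first claim take $\Delta=0$ and suppose $|\Psi_{b,\rho}(y)|\le1$. By \eqref{periods}, the imaginary part of the period matrix has the block form
\[
\begin{pmatrix}Y'&O(1)\\O(1)&Y''+O(1)\end{pmatrix},
\]
with $Y'$ uniformly positive definite and $Y''\ge\min_E\ell_E$. Its inverse is bounded, so $a$ and $w$ are bounded. Then $C_w\ell$ is bounded too.

Since $\Delta=0$, an edge on which some coordinate of $w$ is nonzero lies on a directed cycle $c$ for this coordinate. In that coordinate all terms of $\ell w(c)$ have the same sign. So every $\ell_Ew_E$ is bounded, hence so is $M_w\tau$, and hence so are $b'$, $b''$ and $\rho$.

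For the second claim take $b=(0,w(\ell),0,0)$ and define $\rho$ by $M_{w(\ell)}\ell=(0,\rho)$. Both $b$ and $\Psi_{b,\rho}(y)$ are $O(|\Delta|)$ by Lemma~\ref{sard}. Now apply \eqref{R}.
\end{proof}

Formulas \eqref{periods}, \eqref{R} and the lemma do not use $d=ng+r$. They also hold without markings, with $Q=0$.

\section{Counting by volumes}

``Definable'' refers to the o-minimal structure $\RR_{\mathrm{an},\exp}$ \cite{DM}. We use three standard facts \cite{Dr}. In a definable family of sets the number of isolated points is bounded. In a definable family of functions of one variable the number of intervals of monotonicity is bounded. The frontier of a nonempty definable set has smaller dimension than the set. The next lemma is a simple case of the lattice point estimates of \cite{BW}.

\begin{lemma}\label{lattice}
Let $\nu:\RR^k\to\RR$ belong to a fixed definable family, with $|\nu|\le K$ and support in $[-B,B]^k$, $B\ge1$. Then the sum of $\nu$ over any coset of $\ZZ^k$ is $\int\nu+O(KB^{k-1})$, with a constant depending only on the family.
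\end{lemma}

\begin{proof}
On a line parallel to an axis $\nu$ has total variation $O(K)$, so its sum and its integral on that line differ by $O(K)$. Replace the $k$ summations by integrations one at a time.
\end{proof}

In each chart $U$ choose a small subanalytic neighborhood $U'\Subset U$ of the center, invariant under its automorphism group $G$, such that $U'/G$ embeds in the coarse space of $\Mb$. Partition this compact space into finitely many subanalytic pieces, each lying in one $U'/G$. On $\tilde U$ let $\chi_U$ equal $1/|G|$ at the points with $0\le\Re\tau_E<1$ lying over the preimage in $U'$ of the piece, and $0$ elsewhere. The weights of the points over any $y\in\M$ then sum to $1/|\Aut y|$. Put
\[
\nu(b,\rho)=\sum_U\ \sum_{y\text{ isolated zero of }\Psi_{b,\rho}}\chi_U(y).
\]
On strips $\Psi$ is definable in all variables, including $\Delta$. So $\nu$ is definable and uniformly bounded. By Lemma~\ref{bounded} it vanishes unless $b=O(|\Delta|)$.

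\begin{definition}
$N^\alg_\Delta$ is the number of isolated tuples $(C,\mathbf p,\mathbf x,f)$ with $C$ smooth of genus $g$, $f$ of order $v_i$ at $p_i$, and $f(x_j)\in P_jT_j$, for Zariski general $P_1,\dots,P_l\in T$.
\end{definition}

The solutions form the fiber over $P$ of a morphism from a closed substack of $\M$ to $Q\otimes\CC^*$, so this number is well defined. No multiplicities enter.

\begin{proposition}\label{volume}
The limit $\Vol(\Delta)=\lim_{k\to\infty}k^{-D}N^\alg_{k\Delta}$ exists. For every $\rho\in Q_\RR$,
\[
\Vol(\Delta)=\delta\int_{\RR^D}\nu(b,\rho)\,db,\qquad N^\alg_\Delta=\Vol(\Delta)+O(|\Delta|^{D-1}).
\]
\end{proposition}

\begin{proof}
Write $I(\Delta,\rho)=\delta\int\nu\,db$. The set $\ee(Q_\RR+i\rho)$ is Zariski dense, so we can choose $\alpha$ with $P=\ee(\alpha+i\rho)$ general. Since $\Phi$ is continuous and $\Lambda_\alpha$ is discrete, the isolated solutions are the isolated zeros of the $\Psi_{b,\rho}$ with $b\in\Lambda_\alpha$. By Lemma~\ref{lattice},
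\[
N^\alg_\Delta=\delta\sum_{b\in\Lambda_\alpha}\nu(b,\rho)=I(\Delta,\rho)+O(|\Delta|^{D-1}),
\]
uniformly in $\rho$. Now $\Psi$ is linear in $(\Delta,b,\rho)$, so $I(k\Delta,k\rho)=k^DI(\Delta,\rho)$. Apply the estimate to $(k\Delta,k\rho)$, divide by $k^D$ and let $k\to\infty$.
\end{proof}

Weighting each zero by the value of a continuous function $\varphi$ on $\Mb$ defines a measure $\lambda_\rho$ of total mass $\Vol(\Delta)$. Changes of cycles preserve $db$, so $\lambda_\rho$ can be computed in any chart. For $\varphi$ supported in $U'/G$,
\begin{equation}\label{measure}
\lambda_\rho(\varphi)=\frac{\delta}{|G|}\int\sum_y\varphi(y)\,db,
\end{equation}
where $y$ runs over the isolated zeros of $\Psi_{b,\rho}$ over $U'$ with $0\le\Re\tau_E<1$.

\section{Weights of vertices}

Let $u=(u_1,\dots,u_m)$ be vectors in $N_\RR$ with sum zero. On $\M_{\gamma,m}$, the $A$- and $B$-periods of the real normalized differential define a local map $\beta_u=(a,b')$ to $N_\RR^{2\gamma}$, the \emph{Betti map}.

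\begin{definition}
If $\dim\M_{\gamma,m}=n\gamma$, that is, if $m=(n-3)\gamma+3$, put
\[
\mu_\gamma(u)=\int_{\M_{\gamma,m}}|\beta_u^*(da\,db')|.
\]
Otherwise put $\mu_\gamma(u)=0$. The \emph{multiplicity} of a regular tropical curve is
\[
\mult(\Gamma,w)=\frac{\delta\,|\det M_w|}{|\Aut\Gamma|}\prod_V\mu_{g_V}(\text{outgoing slopes at }V).
\]
\end{definition}

The integral is finite, because on strips $\beta_u$ is bounded and definable. A trivalent rational vertex has weight $1$. If $\gamma\ge1$ and the $u_i$ do not span $N_\RR$, then $\beta_u$ maps to a proper subspace and the weight is $0$. Spanning requires $m\ge n+1$, that is, $(n-3)(\gamma-1)\ge1$. So \emph{other vertices have nonzero weight only if $n\ge4$ and $\gamma\ge2$}.

Let $z$ be the vector of $B$-periods of the differential with the given polar parts and zero $A$-periods. Let $Y$ be the imaginary part of the period matrix, so that $a=-Y^{-1}\Im z$. The Betti form
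\[
\theta=\sum_k\langle da_k\wedge db'_k\rangle=i\partial\bar\partial\langle\Im z,Y^{-1}\Im z\rangle
\]
is a semipositive $(1,1)$-form \cite[\S2]{DGH}. Hence $\mu_\gamma(u)=\int\theta^{n\gamma}/(n\gamma)!$, without absolute value. The integrand is polynomial in $u$ and integrable for every $u$. Therefore \emph{$\mu_\gamma$ is a homogeneous polynomial of degree $2n\gamma$}.

The following formula makes the weights explicit. It is not used in later proofs. Let
\[
W_{\gamma,m}(x_1,\dots,x_m)=\int_{\Mb_{\gamma,m}}\exp\Big(\sum x_i\psi_i\Big)
\]
be the Witten--Kontsevich polynomial. Let $\Gamma$ be a stable graph whose legs have slopes $u$, and let $x\in\RR_{>0}^{\Gamma^{[1]}}$. Call $J\subset\Gamma^{[1]}$ \emph{feasible} if some flow satisfies $|w_E|^2\le2x_E$ for all $E\in J$, and put
\[
\epsilon_\Gamma(x)=\sum_{J\text{ feasible}}(-1)^{|\Gamma^{[1]}\setminus J|}.
\]
By pruning, the terms cancel in pairs once some $x_E$ is large. So $\epsilon_\Gamma$ has bounded support.

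\begin{proposition}\label{weights}
For $m=(n-3)\gamma+3$ and integral $u$,
\[
\mu_\gamma(u)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int\epsilon_\Gamma(x)\prod_VW_V\,dx.
\]
The sum is over stable graphs of genus $\gamma$ with $m$ legs. The polynomial $W_V$ of a vertex is evaluated at $x_E$ on each half of an edge $E$, and at $|u_i|^2/2$ on the $i$-th leg.
\end{proposition}

\begin{proof}
Constants may depend on $u$ in this proof. Put $\psi=\frac12\sum|u_i|^2\psi_i$. On each cone $\RR_{\ge0}^{\Gamma^{[1]}}$ let $f(\ell)=\min_w\frac12\sum\ell_E|w_E|^2$, and define $f_k$ in the same way using flows in $k^{-1}N$. It suffices to use pruned flows. So these functions are concave, nondecreasing, uniformly Lipschitz and compatible with contraction of edges, and
\[
f\le f_k\le f+O(1/k)\textstyle\sum\ell_E.
\]
The piecewise linear function $f_k$ defines a $\QQ$-divisor $D_k$ on a toroidal modification of $\Mb_{\gamma,m}$.

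\emph{1) The potential of $\theta$.} Choose local coordinates $t_i$ at $p_i$. Let $h_i$ be the value at $p_i$ of $\Im\int\eta+\frac{u_i}{2\pi}\log|t_i|$, and put $K=\sum\langle u_i,h_i\rangle$. Under a change of the $t_i$, the function $-2\pi K$ transforms as the local weight of a metric on $\psi$. By the reciprocity law for differentials of the first and third kinds, $K-\langle a,\Im z\rangle$ is pluriharmonic. So this metric has curvature $\frac{i}{2\pi}\partial\bar\partial(-2\pi K)=\theta$.

In a chart put $\ell=\Im\tau$. By Lemma~\ref{bounded}, $\Im\int\eta$ changes by $\ell_Ew_E+O(1)$ across the neck $E$. Away from the necks and poles it has bounded oscillation on each component. Summation by parts against the flow $w(\ell)$ gives
\[
K=\sum\ell_E\langle w(\ell)_E,w_E\rangle+O(1)=2f(\ell)+O(1),
\]
because $w-w(\ell)$ is a cycle. The weight is therefore $-f\big((-\log|q_E|^2)_E\big)+O(1)$.

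\emph{2) We have $\int\theta^{n\gamma}=\lim_k(\psi-D_k)^{n\gamma}$.} Pull back to a smooth projective variety $X$, generically finite over $\Mb_{\gamma,m}$, on which the boundary is a simple normal crossings divisor $\sum X_i$ with connected intersections. Let $y_i\ge0$ be minus the logarithm of the squared norm of an equation of $X_i$, for a smooth metric with curvature $\omega_i$. Relative to a smooth metric on $\psi$, the form $\theta$ has a potential $\phi$. Locally $\phi=-f(y)+O(1)$, where $f$ is pulled back to the cones of $X$.

Extend each linear piece of $f_k$ on each cone to a linear form in all the $y_i$, giving the missing variables a fixed coefficient larger than the Lipschitz constant. On every cone each such form is at least $f_k$. Let $-\phi_k$ be the minimum of these forms. Then locally $\phi_k=-f_k(y)+O(1)$, and up to additive constants
\[
\phi-\varepsilon_k\textstyle\sum y_i\le\phi_k\le\phi,\qquad\varepsilon_k\to0.
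\]
The coefficients of the linear forms are bounded. So for a sufficiently positive K\"ahler form $\omega$, independent of $k$, all three functions are potentials of positive currents in the class $\psi+[\omega]$. Among such potentials that are locally bounded off a divisor, the more singular one has the smaller Monge--Amp\`ere mass off that divisor \cite[Theorem~1.16]{BEGZ}. As $\phi_k$ has analytic singularities along $D_k$, this gives
\[
\int\Big(\theta+\omega-\varepsilon_k\sum\omega_i\Big)^{n\gamma}\le(\psi+[\omega]-D_k)^{n\gamma}\le\int(\theta+\omega)^{n\gamma}.
\]
So the middle term tends to the right one. The same holds with $t\omega$ for all $t\ge1$. Both sides are polynomials in $t$ of bounded degree, so it holds for $t=0$.

\emph{3) Evaluation.} Let $\Pi_\Gamma^k=\{x\mid\langle x,\ell\rangle\ge f_k(\ell)\text{ for all }\ell\ge0\}$. By Brion's push-forward formula \cite{Br,PRSS}, $\exp(-D_k)$ pushes forward to the class of the piecewise power series
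\[
F_\Gamma(\ell)=\Big(\prod_E\ell_E\Big)\int_{\Pi^k_\Gamma}e^{-\langle x,\ell\rangle}dx.
\]
The class of such a series is computed as follows \cite[\S6]{HMPPS}. For each $\Gamma$ take the part of $F_\Gamma$ divisible by $\prod\ell_E$ and divide it by $|\Aut\Gamma|\prod\ell_E$. Substitute $\ell_E=-\psi_E-\psi'_E$, push forward from $\prod_V\Mb_V$, and sum over $\Gamma$.

Setting $\ell_E=0$ corresponds to contracting $E$. By inclusion and exclusion, the divisible part is therefore $(\prod\ell_E)\int\epsilon_\Gamma^k(x)e^{-\langle x,\ell\rangle}dx$. Here $\epsilon^k_\Gamma$ is defined like $\epsilon_\Gamma$, with $J$ called feasible if $(x_E)_{E\in J}$ lies in the projection of $\Pi_\Gamma^k$.

Now $\Pi_\Gamma^k$ is the sum of the positive orthant and the convex hull of the points $(|w_E|^2/2)_E$, for pruned flows in $k^{-1}N$. So the $\epsilon_\Gamma^k$ have uniformly bounded support. By convexity of $|w_E|^2$ they converge to $\epsilon_\Gamma$ almost everywhere. Multiply by $\exp\psi$, integrate and let $k\to\infty$.
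\end{proof}

\section{The tropical limit}

We compute $\Vol(\Delta)$ by putting $\rho=tA$ and letting $t\to\infty$. Fix a chart with graph $\Gamma$. A flow $w$ prescribes polar parts on the normalized components, and so defines a product of Betti maps $\beta_w:S\to N_\RR^{2g'}$. The equation $F(s,0)=b'$ means $\beta_w(s)=(a,b')$. At such a point $\partial_sF$ and $d\beta_w$ have the same real rank, by \eqref{R} applied to the components.

\begin{lemma}\label{lift}
Let $w\in R_\Gamma(A)$, and let $s_0$ be a nondegenerate zero of $F(\cdot,0)-b'$. Put
\[
\ell^0=M_w^{-1}(0,A),\qquad \sigma_0=M_w^{-1}\big(b''-H(s_0,0)\big).
\]
For large $t$ the map $\Psi_{b,tA}$ has a unique zero $(s,it\ell^0+\sigma)$ with $(s,\sigma)$ near $(s_0,\sigma_0)$. This zero is nondegenerate, and $(s,\sigma)\to(s_0,\sigma_0)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The equations are $F(s,q)=b'$ and $M_w\sigma+H(s,q)=b''$, where $q_E=\zeta_E\ee(\sigma_E)$ and $\zeta_E=\exp(-2\pi t\ell^0_E)$. Apply the implicit function theorem at $\zeta=0$.
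\end{proof}

\begin{lemma}\label{limit}
The following holds for almost all $(b,A)$. Let $(s_j,\tau_j)$ be zeros of $\Psi_{b,t_jA}$ with $t_j\to\infty$, $q_j\to0$ and $s_j\to s_0\in S$. Then the hypotheses of Lemma~\ref{lift} hold, and for large $j$ these zeros are the ones constructed there.
\end{lemma}

\begin{proof}
In the limit $F(s_0,0)=b'$. By the theorems of Sard and Fubini we may assume that $(a,b')$ is a regular value of $\beta_w$. So $\partial_sF$ is surjective at $s_0$, and $\dim S\ge ng'$.

Put $\ell_j=\Im\tau_j$. Then $M_w\ell_j=(0,t_jA)+O(1)$. Hence $(0,A)$ lies in the image of $M_w$, and $\ell_j$ is at bounded distance from the affine space $M_w^{-1}(0,t_jA)$. All entries of $\ell_j$ tend to infinity, so this space contains a positive vector. Thus $w$ is the flow of a tropical curve matching $A$.

By Lemma~\ref{sard} we may assume that $C_w$ is surjective. If $M_w$ is not surjective, its image then meets $0\oplus Q_\RR$ in a proper subspace, and we may assume that $A$ lies outside it. So $M_w$ is surjective, and $|\Gamma^{[1]}|\ge nh+r$.

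Since $\dim S+|\Gamma^{[1]}|=d=ng'+nh+r$, both inequalities are equalities and both maps are bijective. Finally, $\tau_j-it_j\ell^0=M_w^{-1}(b''-H(s_j,q_j))$ tends to $\sigma_0$.
\end{proof}

\begin{proposition}\label{integral}
For almost all $A\in Q_\RR$,
\[
\Vol(\Delta)=\sum_\Gamma\int_{R_\Gamma(A)}\mult(\Gamma,w)\,dw.
\]
\end{proposition}

\begin{proof}
Cover each stratum $\M_\Gamma\subset\Mb$ by countably many sets $U'/G$ centered on it. Take $A$ such that in each of these charts Lemma~\ref{limit} holds for almost all $b$. Let $\lambda$ be a weak limit of the $\lambda_{tA}$ along a sequence $t\to\infty$. Since $\Mb$ is compact, $\lambda$ has mass $\Vol(\Delta)$. We compute its restriction to $\M_\Gamma$.

Let $\varphi$ be continuous and supported in one $U'/G$. Let $\kappa_\varepsilon$ be a $G$-invariant continuous cut-off function, equal to $1$ for $|q|\le\varepsilon^2$ and to $0$ for $|q|\ge\varepsilon$. A diagonal argument gives $\varepsilon_j\to0$ and $t_j\ge1/\varepsilon_j$ with
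\[
\int_{\M_\Gamma}\varphi\,d\lambda=\lim_j\lambda_{t_jA}(\varphi\kappa_{\varepsilon_j}).
\]
Evaluate the right side by \eqref{measure}. The integrands are uniformly bounded and have uniformly bounded support, so we may pass to the limit for each $b$.

At the zeros of Lemma~\ref{lift} the coordinate $q$ is exponentially small in $t_j$, so $\kappa_{\varepsilon_j}=1$ there for large $j$. By the two lemmas, for almost all $b$ the limit is zero if $w\notin R_\Gamma(A)$. For $w\in R_\Gamma(A)$ it is the sum of $\varphi(s_0,0)$ over those $s_0\in\beta_w^{-1}(a,b')$ with $\Re\sigma_0\in(0,1)^{\Gamma^{[1]}}$. Here we have discarded the null set of $b''$ for which some coordinate of $\Re\sigma_0$ is an integer.

For fixed $a,w,b',s_0$, the condition on $\sigma_0$ confines $b''$ to a parallelotope of volume $|\det M_w|$. Integrating next over $(a,b')$, the area formula gives
\[
\int_{\M_\Gamma}\varphi\,d\lambda=\frac\delta{|G|}\int_{R_\Gamma(A)}|\det M_w|\int_S\varphi\,|\beta_w^*(da\,db')|\;dw.
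\]
Now $\M_\Gamma=[\prod_V\M_V/\Aut\Gamma]$. The Jacobian of the product map $\beta_w$ vanishes unless $\dim\M_V=ng_V$ for every $V$. Hence $\lambda(\M_\Gamma)=\int_{R_\Gamma(A)}\mult(\Gamma,w)\,dw$.
\end{proof}

\section{The virtual count}

We use the description of logarithmic Gromov--Witten invariants of toric varieties by Abel--Jacobi maps \cite{Ho,MW,RU}, and take it as our definition.

Let $J$ be the generalized Jacobian over $\Mb$ of line bundles of multidegree zero trivialized at the $x_j$. Then $\mathcal G=(J\otimes N)/\prod T_j$ is semi-abelian of relative dimension $d$, and $P$ is a constant section of it. The divisor $\sum v_ip_i$ defines a section $\mathrm{aj}$ over $\M$. By Abel's theorem and reciprocity, in a chart we can identify $\operatorname{Lie}\mathcal G$ with $\CC^d$ so that the logarithms of $\mathrm{aj}/P$ are the $\Psi_{b,\rho}$ with $b\in\Lambda_\alpha$.

The cones $\{\ell\ge0\mid M_w\ell=0\}$, for all $\Gamma$ and all integral $w$, form a cone complex. A unimodular subdivision of it defines a smooth toroidal stack $\M^\lozenge\to\Mb$ containing $\M$ as a dense open set. The monomials $\ee(M_w\tau)$ are units on the corresponding toric charts, so $\mathrm{aj}$ extends to $\M^\lozenge$.

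The locus where $\mathrm{aj}/P$ has a logarithm of norm less than $1$ is relatively compact in $\M^\lozenge$. It suffices to check this for sequences in $\M$, which we may take in one strip. By Lemma~\ref{bounded} the corresponding $b\in\Lambda_\alpha$ are bounded, hence constant along a subsequence. Then $M_w\Im\tau$ is bounded. So $\Im\tau$ stays at bounded distance from the cone of $w$, and a subsequence converges in $\M^\lozenge$. This argument is locally uniform in $P$. The following number is therefore defined and independent of $P$.

\begin{definition}
$N^\vir_\Delta$ is $\delta$ times the intersection number of the sections $\mathrm{aj}$ and $P$ over $\M^\lozenge$.
\end{definition}

\begin{proposition}\label{virtual}
$N^\vir_\Delta=\Vol(\Delta)+O(|\Delta|^{D-1})$.
\end{proposition}

\begin{proof}
Pull back to a smooth projective cover of $\Mb$ that is given in charts by extracting roots of the $q_E$ \cite{BP}. Subdivide the cones accordingly, and divide all counts by the degree of the cover. This only widens the strips.

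Choose finitely many real analytic sections that generate $\operatorname{Lie}\mathcal G$ over $\RR$, and let $\sigma_\xi$ be their linear combination with coefficients $\xi$. For almost all small $\xi$, the section $\log(\mathrm{aj}/P)-\sigma_\xi$ is transverse to zero on every stratum of $\M^\lozenge$. So its zeros lie over $\M$, and their signed number is $N_\Delta^\vir/\delta$.

Define $\nu_\xi$ like $\nu$, counting the nondegenerate zeros of $\Psi_{b,\rho}-\sigma_\xi$ with signs. This is a bounded definable family, supported in $b=O(|\Delta|)$ by Lemma~\ref{bounded}. Hence for almost all small $\xi$
\[
N^\vir_\Delta=\delta\sum_{b\in\Lambda_\alpha}\nu_\xi(b,\rho)=\delta\int\nu_\xi(b,\rho)\,db+O(|\Delta|^{D-1}),
\]
with a constant independent of $\xi$ and $\rho$. By dominated convergence and Proposition~\ref{volume}, it suffices to show that $\nu_\xi\to\nu$ for almost all $(b,\rho)$ as $\xi\to0$.

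By Lemma~\ref{bounded}, a zero $y$ of $\Psi_{b,\rho}-\sigma_\xi$ satisfies $\Phi(y)=(b,\rho)+O(|\xi|)$. View the graph of $\Phi$ over $\{\chi_U\ne0\}$ as a definable subset of $U\times\RR^{2d}$. Its frontier has dimension less than $2d$, so the limit values of $\Phi$ at nodal curves form a null set. Thus for almost all $(b,\rho)$ the zeros stay in a compact subset of $\tilde U$. Moreover, almost all $(b,\rho)$ are regular values of $\Phi$ that are not attained at a discontinuity of $\chi_U$. For these, the implicit function theorem gives $\nu_\xi(b,\rho)=\nu(b,\rho)$ for small $\xi$. All signs are positive because $\Psi_{b,\rho}$ is holomorphic.
\end{proof}

\section{The Main Theorem}

Let $\Sigma$ be any complete fan having the $v_i$ on its rays. The morphisms counted by $N_\Delta^\alg$ are the torically transverse maps from smooth curves of genus $g$ to $X(\Sigma)$, with labelled contact orders $\Delta$, that meet general orbits of $T_1,\dots,T_l$. On the tropical side we count as follows.

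\begin{definition}
For $A\in Q_\RR$ put
\[
\boxed{\,N^\trop_\Delta(A)=\sum_\Gamma\ \sum_{w\in R_\Gamma(A)\text{ integral}}\mult(\Gamma,w).\,}
\]
The first sum is over isomorphism classes of stable graphs of genus $g$ with $e+l$ legs. The second is finite by Lemma~\ref{sard}.
\end{definition}

\begin{theorem}\label{main}
There is a constant $C$, depending only on $n,g,e,\mathbf L$, such that the following holds for almost all $A\in Q_\RR$ and all degrees $\Delta$.

1) Each of $N^\alg_\Delta$, $N^\vir_\Delta$ and $N^\trop_\Delta(A)$ differs by at most $C|\Delta|^{D-1}$ from
\[
\boxed{\,\Vol(\Delta)=\lim_{k\to\infty}\frac{N^\alg_{k\Delta}}{k^D}=\sum_\Gamma\int_{R_\Gamma(A)}\mult(\Gamma,w)\,dw.\,}
\]

2) If $n\le3$ or $g\le1$, only trivalent graphs with rational vertices contribute, and $N^\trop_\Delta(A)\le N^\alg_\Delta$.

3) Let $n\ge3$ and $e\ge(n-3)g+4$, and let $\mathbf L$ be Zariski general with the given codimensions. Then there is a nonzero homogeneous polynomial $\mathcal P$ on the space of real degrees with the following property. On any closed cone where $\mathcal P$ vanishes only at $0$, one has $\Vol(\Delta)\ge c|\Delta|^D$ for some $c>0$.

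4) Let $n=3$, and let $\mathbf L$ be arbitrary. If the $v_i$ span $N_\RR$ and the genus zero number for $(\Delta,\mathbf L)$ is nonzero, then $\Vol(\Delta)>0$ in every genus.
\end{theorem}

\begin{corollary}
In the situation of (3), the ratios $N^\trop_\Delta(A)/N^\alg_\Delta$ and $N^\vir_\Delta/N^\alg_\Delta$ are $1+O(1/|\Delta|)$ for large $\Delta$ in any such cone, with a constant depending on the cone. In particular they tend to $1$ along a set of degrees of density one.
\end{corollary}

\begin{remark}
1) The bound on $e$ in (3) says that the expected dimension $3g-3+e-ng$ of the space of maps modulo $T$ is positive. Example~\ref{rigid} treats a case where it is zero.

2) For $g=0$ we have $N^\alg_{k\Delta}=k^DN^\alg_\Delta$, and each graph has a single flow. So (1) becomes the exact correspondence of \cite{NS}, with labelled ends.

3) Suppose that any $n$ of the $v_i$ are independent and $e\ge2ng+n-1$. Then for general $P$ \emph{all} solutions are isolated and reduced. This is clear for $g=0$, so let $g\ge1$ and fix $C$. The map $\mathbf p\mapsto\sum v_ip_i\in\operatorname{Jac}(C)\otimes N$ fails to be submersive only if there is a nonzero $\omega\in\operatorname{Hom}(N,H^0(K_C))$ with $\omega(v_i)$ vanishing at $p_i$ for all $i$. At most $n-1$ of the $\omega(v_i)$ are zero, so such $\mathbf p$ form a set of dimension at most $ng+n-2<e-ng$. The corresponding locus in $\M$ has dimension less than $r$, so it contains no solution for general $P$. Off it, the locus of integral periods is smooth of dimension $r$, and generic smoothness applies.
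\end{remark}

\noindent\emph{Proof of the theorem.}\\[1ex]
\emph{1) The three counts.} There are countably many degrees, so almost every $A$ satisfies Proposition~\ref{integral} for all of them. In view of Propositions~\ref{volume} and~\ref{virtual}, it remains to compare the tropical sum with the integral. They agree for graphs with $h=0$. In general, $\mult(\Gamma,w)$, extended by zero outside $R_\Gamma(A)$, is semialgebraic in $(\Delta,A,w)$, because the vertex weights are polynomials. It is supported in $w=O(|\Delta|)$, where it is $O(|\Delta|^{nh+r+2n(g-h)})$. Lemma~\ref{lattice} with $k=nh$ gives the error $O(|\Delta|^{D-1})$.\\[1ex]
\emph{2) The lower bound.} The first claim in (2) was shown in Section~4. For a trivalent graph with rational vertices, $S$ is a point and $G=\Aut\Gamma$. Let $w\in R_\Gamma(A)$ be integral. Lemma~\ref{lift} gives a nondegenerate solution for $P=\ee(itA)$ for each integral $b''$, once $t$ is large. Two pairs $(w,b'')$ give the same point of $U$ only if the flows agree and the $b''$ are congruent modulo $M_w\ZZ^{\Gamma^{[1]}}$. So each $w$ yields $|\det M_w|$ points of $U$. They persist when $P$ is moved to a nearby general point. This proves (2).\\[1ex]
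\emph{3) A criterion for positivity.} Suppose there is a regular trivalent curve with rational vertices, of real degree $\Delta_0$. By Lemma~\ref{lift}, $\Phi$ has a regular point $y$. Regularity at $y$ is the nonvanishing of a determinant that is algebraic in $\mathbf L$ and a homogeneous polynomial $\mathcal P$ in $\Delta$. So $\mathcal P\ne0$ for general $\mathbf L$.

Let $\mathcal P(\Delta_1)\ne0$. For all $\Delta$ near $\Delta_1$, the map $\Phi$ sends a neighborhood of $y$ diffeomorphically onto a set containing a fixed ball. So $I(\Delta,\rho)\ge c>0$ for a fixed $\rho$, in the notation of the proof of Proposition~\ref{volume}. By homogeneity $\Vol(\Delta)\ge c'|\Delta|^D$ in a conical neighborhood of $\Delta_1$. For (3) and (4) it therefore suffices to construct one such tropical curve.\\[1ex]
\emph{4) Raising the genus.} Call two edges or ends \emph{skew} if their slopes $w',w''$ and the difference $u=y''-y'$ of points on them are linearly independent. Suppose a regular trivalent curve has a skew pair. Write $u=u_1+\dots+u_{n-2}$, where $w',w'',u_1,\dots,u_{n-2}$ is a basis. Join $y'$ to $y''$ by a chain of edges with slopes $\varepsilon u_i$. Balance its inner vertices with $n-3$ new ends, and balance $y'$ and $y''$ by changing old slopes by $O(\varepsilon)$. If $n=3$ the degree need not change.

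Divide the columns of the new $M_w$ that belong to the chain by $\varepsilon$, and let $\varepsilon\to0$. The limit system consists of the old one and the closing condition for the new cycle. By the choice of basis, the latter determines the positions of $y',y''$ and the $n-2$ rescaled lengths. So the limit is invertible and has a positive solution. Both properties persist for small $\varepsilon$, as does the skew pair. We have raised $g$ by $1$ and $e$ by $n-3$.\\[1ex]
\emph{5) Genus zero.} It remains to find a regular tree with a skew pair and $e_0=e-(n-3)g$ ends.

For (3) we build it along a path starting with an end. Let $w$ be the current slope. Let $W\subset N_\RR/\RR w$ be the space of displacements of the current edge that are allowed by the part already built. We arrange that such a displacement determines the deformation of that part. Initially $\dim W=n-1$.

If $\dim W\ge c_j-1$ for the next marking, attach that marking with $L_j$ general. This lowers $\dim W$ by $c_j-1$. Otherwise $\dim W\le n-2$, and we attach an end so that the new slope $w'$ is general. The preimage of $W$ in $N_\RR$ then injects into $N_\RR/\RR w'$, so $\dim W$ rises by $1$. Once an end has been attached in this way, every later marking leaves $W=0$. Since $\sum(c_j-1)=(n-1)+(e_0-2)$, we finish with $W=0$ after attaching $e_0-2$ ends. The last edge of the path is the remaining end, and the tree is regular. As $e_0\ge4$, the path has three successive general slopes and hence a skew pair.

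For (4), the genus zero case of (1) provides a regular trivalent tree of degree $\Delta$. Give it general edge lengths, and let $v_1,v_2,v_3$ be independent. If there is no skew pair, all slopes between the ends $i,j\le3$ lie in the span of $v_i,v_j$. At the vertex where the three paths meet, the outgoing slopes then lie in $\RR v_1$, $\RR v_2$, $\RR v_3$. They sum to zero, so they vanish. This is impossible, since a bounded edge of slope zero gives a zero column of $M_w$.\qed

\section{Examples}

\begin{example}
\emph{Curves in $\PP^3$ meeting each coordinate plane in a single point.} Let $N=\ZZ^4/\ZZ(1,1,1,1)$, let $v_1,\dots,v_4$ be the images of the unit vectors, and let $L_1=L_2=0$. Then $N^\alg_{k\Delta}$ counts such maps of degree $k$ through two general points. By parts (1) and (4) of the theorem it equals $V_gk^{6g+3}+O(k^{6g+2})$ with $V_g>0$. Clearly $V_0=1$. We show that
\[
V_1=1/60.
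\]

Up to a null set of flows, the unmarked curves are quadrilaterals with one end at each vertex. Scale the four edge lengths to have sum $1$. They are then, up to sign, the maximal minors of $C_w$, and $dw$ is the Lebesgue measure in any three of them. A way to place the markings and rescale so as to match $A$ is a crossing of the projection of the curve along $A$. Its multiplicity is $|\det(u,w',w'')|$, where $w',w''$ are the two slopes and $u$ joins the two points.

Take $A=v_4+\varepsilon v_3+o(\varepsilon)$ and let $\varepsilon\to0^+$. The projection tends to a triangle with ends $v_1=(1,0)$, $v_2=(-1,-1)$, $v_3=(0,1)$. The fourth end leaves a point of the triangle vertically downwards. Let $a_1,a_2$ be the edge lengths of the two upper sides, $a=a_1+a_2$, and $c=1-a$ the edge length of the lower side. The horizontal slope is $c$ on the upper sides and $a$ on the lower side, and the area is $a_1a_2c/2$.

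There is a crossing exactly when the fourth end starts on an upper side. Its multiplicity is $a$ times the vertical distance to the lower side. Integrating over the starting point gives $a/c$ times the area. Thus
\[
V_1=\iint_{a_1+a_2\le1}\frac{a_1a_2a}{2}\,da_1da_2=\int_0^1\frac{a^4}{12}\,da=\frac1{60}.
\]
As a check, let $\varepsilon\to0^-$ instead. The fourth end now points upwards. Its crossings with the upper sides contribute $1/360$ and those with the third end contribute $1/72$. The sum is again $1/60$.
\end{example}

\begin{example}\label{rigid}
\emph{Vertices of higher genus are necessary.} Let $n=4$, $g=2$, $e=5$, and let the $v_i$ span $N_\RR$. Take $L_1=0$, and let $L_2$ be a plane complementary to the span of $v_1,v_2$.

After forgetting the markings, a trivalent graph with rational vertices has $8=ng$ edges. If $C_w$ is surjective it is therefore injective, and it has no positive vector in its kernel. So there is no regular curve of this kind, in any degree $k\Delta$.

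On the other hand, Gao \cite[Theorem~1.2$'$]{Ga} proves that the Betti map of $(p_1-p_5,\dots,p_4-p_5)$ on $\M_{2,5}$ has generic real rank $16$. It differs from $\beta_\Delta$ by a linear isomorphism, so $\mu_2(\Delta)>0$. The curve with one vertex of genus two and with the markings on the first two ends is regular, and it matches an open set of $A$. Hence $\Vol(\Delta)>0$. The number of algebraic curves of degree $k\Delta$ grows like $k^{18}$, and regular trivalent tropical curves account for none of them.
\end{example}

\end{document}
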